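\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Cay}{\mathsf{Cay}}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\title{Sensitivity of mixing times and conditional collision probability\\ on bounded degree Cayley graphs}
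\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Does a bounded change of generators preserve the order of the total variation mixing time of a finite group? Hermon and Kozma showed that it need not when the degree is unbounded, and left the case of bounded degree open.

We settle that case. We construct groups of order $n$ with $18$ generators such that adding the square of one generator, together with its inverse, multiplies the mixing time by $\Omega(\log\log n/\log\log\log n)$. Raising the weight of one generator and its inverse from $1$ to $1+o(1)$ has the same effect.

The same method gives, for every $d\ge3$, Cayley graphs of degree $d$ and diameter $D$ with mixing time $\Omega(dD^2\log D)$. This answers negatively the question, posed in the book of Levin and Peres, of whether transitive graphs mix in time $O(dD^2)$.

Our analysis parallels the relation between collision probability and eigenvalue multiplicity used by d'Orsi, Jones, Ruotolo, Vadhan and Zhang. We bound collision probability after conditioning on the trajectory of the walk in a quotient group.
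\end{abstract}

\section{Introduction}\label{sec:intro}

The mixing time of a graph is the time a random walk needs in order to forget its starting point. We study it on Cayley graphs $\Cay(\Gamma,S)$, where $\Gamma$ is a finite group, $S=S^{-1}$ generates $\Gamma$, and $g$ is joined to $gs$ for every $s\in S$.

\begin{definition}[Mixing time]
Let $G$ be a connected vertex-transitive graph on $n$ vertices. Let $\mu_t$ be the law at time $t$ of the simple random walk that starts at a fixed vertex and jumps at rate one, and let $u$ be the uniform distribution. Then
\[
\tmix(G):=\min\{t\ge0:\ \|\mu_t-u\|_{\TV}\le 1/4\}.
\]
\end{definition}

Using the lazy discrete-time walk instead changes $\tmix$ by at most a universal factor \cite[Theorem 20.3]{LP17}, so all our results apply to that walk too.

One would like to read the order of $\tmix$ from the coarse geometry of the graph. Two questions make this hope precise. The first is a finite counterpart of the stability problem for the Liouville property; see \cite{DP13,HK24}. The second is on the list of open problems in \cite[Chapter 26]{LP17}.

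\begin{question}\label{q:robust}
Let $S,S'$ be generating sets of $\Gamma$ of bounded size, each consisting of words of bounded length in the other. Must the mixing times of $\Cay(\Gamma,S)$ and $\Cay(\Gamma,S')$ be within a bounded factor?
\end{question}

\begin{question}\label{q:diam}
Does every vertex-transitive graph of degree $d$ and diameter $D$ satisfy $\tmix\le O(dD^2)$?
\end{question}

We first review the evidence on both sides.

\paragraph{Spectral quantities.}
Let $\lambda_2$ be the spectral gap of the normalized Laplacian. Both answers are positive for the relaxation time $1/\lambda_2$. In fact, a bounded change of generators changes every eigenvalue by a bounded factor, so it also preserves the order of the $\ell_2$ mixing time \cite{DSC93}. Since $\Omega(1/\lambda_2)\le\tmix\le O(\log n/\lambda_2)$, either statement can fail by at most a factor $O(\log n)$.

\paragraph{Graphs without symmetry.}
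Ding and Peres \cite{DP13} constructed graphs of bounded degree whose mixing time changes by a factor of order $\log n/\log\log n$ under a bounded change of edge weights. Hermon \cite{Her18} showed that the uniform mixing time is sensitive as well. These graphs have distinguished regions, and the weights decide which of them the walk passes through. They are far from transitive.

\paragraph{Cayley graphs of unbounded degree.}
The closest earlier result is due to Hermon and Kozma \cite{HK24}. They found pairs of Cayley graphs, related by a bounded distortion of the metric, whose mixing times differ by a factor $\Omega(\log\log\log n)$. Their degrees tend to infinity, so Question~\ref{q:robust} remained open.

\paragraph{Graphs of moderate growth.}
On Cayley graphs of bounded degree and moderate growth, $\tmix=\Theta(D^2)$ \cite{DSC94}, and both answers are positive. This covers all such Cayley graphs with $D\ge n^{\Omega(1)}$ \cite{BT16}; see \cite{Guo26} for the vertex-transitive setting. A related condition comes from the work of d'Orsi, Jones, Ruotolo, Vadhan and Zhang \cite{DJRVZ24} on Sparsest Cut. They bound the multiplicity of $\lambda_2$ by the ratio of the collision probabilities at times $t$ and $2t$. Their argument also shows that $\tmix=\Theta(1/\lambda_2)$ when this ratio is bounded, as we recall in Section~\ref{sec:techniques}.

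\paragraph{Lamplighter graphs.}
The lamplighter walk on $\Z_2\wr\Z_N$ mixes in time $\Theta(N^2)$ in total variation and in time $\Theta(N^3)$ in $\ell_2$ \cite{HJ97,PR04}. Its $\ell_2$ mixing time is therefore a poor guide to $\tmix$. Our examples are lamplighters in which different generators of a non-Abelian lamp group act from far apart positions. This device was used for infinite groups by Kassabov and Pak \cite{KP13} and by Brieussel and Zheng \cite{BZ21}.

\subsection{Results}

We answer both questions in the negative:
\begin{enumerate}
\item The mixing time of a Cayley graph of bounded degree is not robust, in either direction, to a bounded change of generators. It is not even robust to a $1+o(1)$ change of weights.
\item The bound $\tmix\le O(dD^2)$ fails for every degree $d\ge3$.
\end{enumerate}

\subsubsection{Changing the generators}

\begin{theorem}\label{thm:sensitive}
There are groups $\Gamma$ of arbitrarily large order $n$ with symmetric generating sets
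\[
S\subset S'\subset S''\subset S\cup S^2,\qquad |S|=18,\quad |S'|=20,\quad |S''|=22,
\]
whose Cayley graphs $G,G',G''$ satisfy
\[
\tmix(G')\ge\Omega\Big(\frac{\log\log n}{\log\log\log n}\Big)\cdot\tmix(G)
\qquad\text{and}\qquad \tmix(G'')=\Theta(\tmix(G)).
\]
\end{theorem}

The three word metrics are within a factor $2$ of each other. Compared with \cite{HK24}, the degree is bounded and the ratio is almost exponentially larger. The same graphs are sensitive to much smaller perturbations.

\begin{theorem}\label{thm:weights}
For the graphs $G$ of Theorem~\ref{thm:sensitive} there is $w\in S$ such that the following holds for all $0<\delta\le1$. If the walk chooses $w$ and $w^{-1}$ with weight $1+\delta$ and every other generator with weight $1$, then its mixing time is at least
\[
\Omega\Big(\frac{\log\log n}{\log\log\log n+\log(1/\delta)}\Big)\cdot\tmix(G).
\]
\end{theorem}

\subsubsection{Mixing time and diameter}

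\begin{theorem}\label{thm:diam}
There is $c>0$ such that for every $d\ge3$ there are Cayley graphs of degree $d$ and arbitrarily large diameter $D$ with $\tmix\ge c\,dD^2\log D$.
\end{theorem}

For fixed $d$ these graphs have $\log D=\Theta(\log\log n)$. For both questions we leave open where the worst possible ratio lies between our lower bounds and the upper bound $O(\log n)$.

\subsection*{Organization}
Section~\ref{sec:techniques} explains the ideas and Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:conditional} defines our graphs and proves a general lower bound on their mixing time. Theorem~\ref{thm:diam} is deduced in Section~\ref{sec:diam}. Section~\ref{sec:lamp} constructs the lamp group for Theorems~\ref{thm:sensitive} and~\ref{thm:weights}, which are proved in Section~\ref{sec:sensitive}.

\section{Techniques}\label{sec:techniques}

\subsubsection*{Collision probability and multiplicity}
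On a Cayley graph the collision probability, normalized to equal $1$ at the uniform distribution, is a power sum of the spectrum:
\[
\cp(\mu_t):=n\|\mu_t\|_2^2=1+\sum_{i\ge2}e^{-2\lambda_it}.
\]
An idea used in \cite{DJRVZ24} is to examine this sum well past the relaxation time. A decay rate $\lambda$ that occurs $N$ times remains visible until time about $(\log N)/\lambda$.

This idea first tells us where a counterexample cannot be. Let $\gamma=\sup_t\cp(\mu_t)/\cp(\mu_{2t})$ and choose $t$ with $e^{-2\lambda_2t}=1/(2\gamma)$. Then $\cp(\mu_t)\le\gamma\,\cp(\mu_{2t})\le\gamma+\cp(\mu_t)/2$. Hence $\cp(\mu_t)\le2\gamma$ and $\cp(\mu_{4t})\le5/4$, which gives $\tmix\le2\log(2\gamma)/\lambda_2$. So we need graphs with large $\gamma$. High multiplicity alone cannot settle Question~\ref{q:robust}, however, because the entire spectrum is robust.

We therefore count multiplicity \emph{conditionally}. Our graphs consist of a walker on a cycle and $\Theta(N)$ lamps. Given the trajectory of the walker, the lamps are independent, and their collision probability is
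\[
\prod_x\Big(1+\sum_{\rho\ne1}\dim\rho\cdot\|M_x(\rho)\|_{\mathrm{HS}}^2\Big).
\]
Here $x$ ranges over lamps and $\rho$ over irreducible representations of the lamp group. The matrix $M_x(\rho)$ is essentially a product of projections, and it gains a new factor about once in $N^2$ units of time. The decay rate of this product takes the place of an eigenvalue, and the number of lamps takes the place of its multiplicity.

\subsubsection*{Slow decay (Theorem~\ref{thm:diam})}
Suppose that each new factor shrinks $M_x(\rho)$ by only a constant. The multiplicity then delays mixing until time $N^2\log N$. This happens for the symmetric group on three letters, where two projections meet at an angle of $60$ degrees. On the other hand, a path can set every lamp in three passes, so the diameter is $O(N)$.

A large conditional collision probability does not by itself bound total variation from below. We arrange that all lamps are biased in the same direction for every trajectory, so that one fixed statistic detects the bias.

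\subsubsection*{Exact cancellation (Theorems~\ref{thm:sensitive} and~\ref{thm:weights})}
A product of projections can also vanish exactly. In that case the multiplicity is irrelevant and the walk mixes in time $O(N^2)$. Unlike an eigenvalue bound, such an identity can be destroyed by a small change of weights.

Our lamp has two registers which can be swapped. As the walker crosses a certain arc of the cycle, the relevant matrix entry is multiplied by a sum of two terms, one from each register. The terms are Gauss sums of opposite signs. Each is also damped by a slow Abelian random walk in the center of its register. When the two slow walks have the same generators, their joint law is central in the group algebra, so only the total time spent on them matters and the Gauss sums cancel. When one of them is slightly faster, a fraction $1/\mathrm{polylog}(N)$ of the amplitude survives each crossing. Mixing then takes time $\Omega(N^2\log N/\log\log N)$.

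\section{Preliminaries}\label{sec:prelim}

Logarithms are natural, and constants in asymptotic notation are absolute. From now on \emph{each generator is applied at rate one}, unless another rate is specified. We write $\tau(G)$ for the mixing time of this walk, so $\tmix(G)=d\cdot\tau(G)$ in degree $d$.

We regard a measure on a finite group $A$ as an element of the group algebra, so that multiplication is convolution. The uniform distribution on $A$ is $u_A$. Representations are unitary, and $\rho(u_A)$ is the orthogonal projection onto the $A$-invariant vectors. The walk generated by a symmetric set $S$ has law $e^{-t\Delta}$ at time $t$, where $\Delta=\sum_{s\in S}(1-s)$.

\begin{definition}[Collision probability]
For a distribution $\nu$ on $A$, let $\cp(\nu)=|A|\sum_g\nu(g)^2$ and
\[
\chi(\nu)=\sqrt{\cp(\nu)-1}=|A|^{1/2}\,\|\nu-u_A\|_2 .
\]
\end{definition}

The Cauchy--Schwarz inequality and Plancherel's formula give the following.

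\begin{fact}\label{fact:cp}
$\|\nu-u_A\|_{\TV}\le\chi(\nu)/2$, and $\|\nu-u_A\|_2\le\max_{\rho\neq1}\|\rho(\nu)\|$, where the maximum is over nontrivial irreducible representations and $\|\cdot\|$ is the operator norm.
\end{fact}

\begin{fact}\label{fact:gap}
If $\Cay(A,S)$ has diameter at most $D$, then $\|\rho(e^{-t\Delta})-\rho(u_A)\|\le e^{-t/D^2}$ for every representation $\rho$ of $A$.
\end{fact}
\begin{proof}
Let $v$ be a unit vector with $\rho(u_A)v=0$. Averaging over $g\in A$,
\[
2=\E_g\|v-\rho(g)v\|^2\le D^2\sum_{s\in S}\|v-\rho(s)v\|^2=2D^2\ip{v,\rho(\Delta)v}.\qedhere
\]
\end{proof}

Let $W_t$ be the walk on $\Z$ that starts at $0$ and jumps at rate one in each direction.

\begin{fact}\label{fact:exit}
The exit time of $W$ from $(-N,N)$ has mean $N^2/2$ and exceeds $N^2/4$ with probability at least $1/2$. The time spent at $0$ before the exit is exponential with mean $N/2$.
\end{fact}
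\begin{proof}
The time that a killed Markov chain spends at its initial state is exponential. The means follow from the martingales $W_t^2-2t$ and $|W_t|-2\int_0^t\mathbf 1\{W_s=0\}\,ds$. The probability bound is Doob's maximal inequality.
\end{proof}

\begin{fact}[Ray--Knight theorem]\label{fact:rk}
Let $h\ge1$ be an integer and let $L(y)$ be the time that $W$ spends at $y$ before hitting $h$. Then $(L(h-j))_{j=0}^{h}$ has the law of $(|B_j|^2/2)_{j=0}^{h}$, where $B$ is a standard planar Brownian motion started at the origin.
\end{fact}

This is the first Ray--Knight theorem \cite[Chapter XI, Theorem 2.2]{RY99} restricted to integer points. Indeed, $W$ is a linear Brownian motion time-changed by half the sum of its local times at the integers.

\section{Conditional collision probability on lamplighter graphs}\label{sec:conditional}

This section introduces the graphs used in all our constructions and proves the lower bound that they share.

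\begin{definition}[Spaced lamplighter]\label{def:lamplighter}
Let $r,N\ge2$, let $S_0,\dots,S_{r-1}$ be symmetric subsets whose union generates a finite group $\Lambda$, and let $I\subseteq\Z_{rN}$ have size at least $N$. The \emph{spaced lamplighter} has vertex set $\Lambda^I\times\Z_{rN}$. From $(g,y)$ one may
\begin{enumerate}
\item replace $y$ by $y\pm1$, or
\item replace the lamp $g_x$ by $g_xs$, where $x\in I$, $y=x+iN$ and $s\in S_i$.
\end{enumerate}
\end{definition}

For $I=\Z_{rN}$ this is a Cayley graph of $\Lambda\wr\Z_{rN}$. Its generators are the two unit shifts and the elements of each $S_i$ placed at coordinate $-iN$.

Put $\Delta_i=\sum_{s\in S_i}(1-s)$. We also allow the elements of $S_i$ to have other symmetric rates, in which case the sum is weighted accordingly. The uniform distribution is always stationary. The walk starts at position $0$ with all lamps equal to the identity, and its position at time $t$ is $W_t\bmod rN$.

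Fix a lamp $x$, represented by an integer in $[0,rN)$. Give the point $x+kN\in\Z$ the \emph{type} $k\bmod r$. Let $T_1$ be the first time that $W$ is in $x+N\Z$, and let $T_{j+1}$ be the first time after $T_j$ that $W$ is at distance $N$ from $W_{T_j}$. We call $[T_j,T_{j+1})$ the $j$th \emph{sojourn} of $x$. Its type $i_j$ is the type of $W_{T_j}$, and its \emph{length} $\ell_j$ is the time spent at the point $W_{T_j}$ during the sojourn. Note that $i_{j+1}=i_j\pm1\pmod r$.

When the walk is stopped at a given time, $K$ denotes the number of sojourns that have begun, and $\ell_K$ counts only time before the stop.

\begin{lemma}\label{lem:product}
Conditioned on $W$, the lamps at a given time are independent, and lamp $x$ has law
\begin{equation}\label{eq:product}
\nu_x=e^{-\ell_1\Delta_{i_1}}\cdots e^{-\ell_K\Delta_{i_K}}.
\end{equation}
In particular, their conditional collision probability is $\prod_{x\in I}(1+\chi(\nu_x)^2)$.
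\end{lemma}
\begin{proof}
Give each triple $(x,i,s)$ with $s\in S_i$ its own Poisson clock, independent of $W$. When it rings, multiply $g_x$ by $s$ if $W\equiv x+iN\pmod{rN}$. This constructs the walk. Different lamps use different clocks, and during one sojourn $W$ visits only one point of $x+N\Z$.
\end{proof}

The next lemma says that if \eqref{eq:product} decays by about $e^{-B}$ per factor, then mixing takes about $(\log N)/B$ sojourns.

\begin{lemma}\label{lem:lower}
Let $\rho$ be a representation of $\Lambda$ with no nonzero invariant vector, and let $\xi$ be a unit vector. Suppose that operators $R_i(\ell)$ of norm at most $1$, a function $b:(0,\infty)\to(0,1]$ and a number $B\ge1$ satisfy the following.
\begin{enumerate}
\item[(i)] $\|\rho(e^{-\ell\Delta_i})-R_i(\ell)\|\le\exp(-\ell N^{-1/4})$ for all $i$ and $\ell$.
\item[(ii)] Whenever $i_{j+1}=i_j\pm1\pmod r$ for all $j$, the number $\ip{\xi,R_{i_1}(\ell_1)\cdots R_{i_K}(\ell_K)\xi}$ is real and at least $\prod_{j\le K}b(\ell_j)$.
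\item[(iii)] $\E[-\log b(\ell)]\le B$ whenever $\ell$ is exponential with mean in $[N/4,N/2]$.
\end{enumerate}
If $N$ exceeds an absolute constant, then $\tau\ge\Omega(N^2\log N/B)$.
\end{lemma}

\begin{proof}
Set $t=N^2\log N/(120B)$. The position alone needs time $\Omega(N^2)$ to mix, so we may assume $t\ge N^2$. Stop the walk at an independent exponential time $T$ of mean $t$. Distance to uniform is convex and nonincreasing in time. The stopped walk is therefore at distance at most
\[
\Pr(T<t/10)+\|\mu_{t/10}-u\|_{\TV}\le 0.1+\|\mu_{t/10}-u\|_{\TV}
\]
from uniform. We show that its distance is at least $0.9-o(1)$, which gives $\tau\ge t/10$.

\emph{The sojourns of one lamp.} The martingale increments $W_{T_{j+1}\wedge T}-W_{T_j\wedge T}$ are orthogonal, and at least $K-1$ of them have absolute value $N$. Hence $N^2(\E K-1)\le\E W_T^2=2t$, and
\[
\E K\le3t/N^2=\frac{\log N}{40B}.
\]
Condition on $T_j<T$. By the strong Markov property and the lack of memory of $T$, the possibly truncated length $\ell_j$ is exponential. Its mean is at most $N/2$ by Fact~\ref{fact:exit}. The sojourn is truncated with probability at most $N^2/(2t)\le1/2$, and given truncation the expected length lost is at most $N/2$. So the mean is at least $N/4$. Summing over $j$, we obtain
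\begin{equation}\label{eq:wald}
\E\sum_{j\le K}-\log b(\ell_j)\le B\,\E K\le\frac{\log N}{40},
\qquad
\E\sum_{j\le K}e^{-\ell_jN^{-1/4}}\le 4N^{-3/4}\,\E K\le N^{-3/4}\log N .
\end{equation}

\emph{The average bias.} Let $a_x$ be the number in (ii) formed from the sojourns of lamp $x$, so that $0<a_x\le1$. By \eqref{eq:wald} and Markov's inequality, with probability at least $0.9$ the average of $-\log a_x$ over $x\in I$ is at most $(\log N)/4$. On this event the average of $a_x$ is at least $N^{-1/4}$, by the inequality of arithmetic and geometric means.

By (i) and telescoping, $|\ip{\xi,\rho(\nu_x)\xi}-a_x|\le\sum_{j\le K}e^{-\ell_jN^{-1/4}}$. By \eqref{eq:wald}, the average of these errors is at most $N^{-1/2}$ with probability $1-o(1)$.

\emph{The statistic.} Let
\[
\Phi(g)=\frac1{|I|}\sum_{x\in I}\operatorname{Re}\ip{\xi,\rho(g_x)\xi}.
\]
We have shown that $\E[\Phi\mid W,T]\ge N^{-1/4}-N^{-1/2}$ with probability at least $0.9-o(1)$. By Lemma~\ref{lem:product}, the conditional variance of $\Phi$ is at most $1/N$. Under the uniform distribution, $\Phi$ has mean $0$ because $\rho(u_\Lambda)=0$, and its variance is again at most $1/N$. By Chebyshev's inequality, the event $\{\Phi\ge N^{-1/4}/2\}$ has probability at least $0.9-o(1)$ for the stopped walk and $o(1)$ under the uniform distribution.
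\end{proof}

\section{Cayley graphs that mix more slowly than their squared diameter}\label{sec:diam}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
Let $\Lambda$ be the symmetric group on three letters, generated by transpositions $s_0,s_1$. Let $G_N$ be the spaced lamplighter with
\[
r=2,\qquad S_0=\{s_0\},\qquad S_1=\{s_1\},\qquad I=\{0,\dots,N-1\}.
\]
Every position allows exactly one lamp move, so $G_N$ is cubic.

\emph{$G_N$ is a Cayley graph.} Let $g\mapsto\bar g$ be the automorphism of $\Lambda$ that exchanges $s_0$ and $s_1$. The automorphism
\[
\alpha(g_0,\dots,g_{N-1})=(\bar g_{N-1},g_0,\dots,g_{N-2})
\]
of $\Lambda^N$ satisfies $\alpha^{2N}=1$. Form the group $\Lambda^N\rtimes\Z_{2N}$ with product $(g,y)(g',y')=(g\,\alpha^y(g'),y+y')$, and let $f=(s_0,1,\dots,1)$. For $y=x+iN$ with $x\in I$, the element $\alpha^y(f)$ has $s_i$ at coordinate $x$ and the identity elsewhere. Thus $G_N$ is the Cayley graph for the generators $(f,0)$ and $(1,\pm1)$.

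\emph{Diameter.} Every element of $\Lambda$ is a subword of $s_0s_1s_0$. While the position advances by $3N$ steps from $0$, each lamp is offered $s_0,s_1,s_0$ in this order. So $3N$ steps and at most $3N$ lamp moves produce any configuration, and $N$ more steps reach any position. Therefore $N\le\diam(G_N)\le7N$.

\emph{Mixing time.} Let $\rho$ be the two-dimensional irreducible representation of $\Lambda$. The reflections $\rho(s_0),\rho(s_1)$ fix unit vectors $\xi_0,\xi_1$, which we choose with $\ip{\xi_0,\xi_1}=1/2$. Let $R_i(\ell)$ be the projection onto $\xi_i$ and let $\xi=\xi_0$. The error in condition (i) of Lemma~\ref{lem:lower} is $e^{-2\ell}$. For $K\ge1$ the number in (ii) is a product of $K+1$ factors from $\{1,1/2\}$, so it is at least $4^{-K}$. The lemma applies with $b=1/4$ and $B=\log4$, and gives $\tau(G_N)\ge\Omega(N^2\log N)$.

\emph{Other degrees.} Take the Cartesian product of $G_N$ with the complete graph on $\Z_{d-2}$. This is a Cayley graph of degree $d$ whose diameter $D$ lies between $N$ and $7N+1$. When every generator has rate one, its first coordinate performs the walk on $G_N$. Hence $\tmix\ge d\cdot\tau(G_N)\ge\Omega(dD^2\log D)$.
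\end{proof}

\section{A lamp group with exact cancellation}\label{sec:lamp}

We now build the lamp group for Theorem~\ref{thm:sensitive}. Let $p\equiv1\pmod4$ be a large prime, let $q$ be a quadratic nonresidue modulo $p$, and put
\[
M=2^p,\qquad m=pM,\qquad N=m^2 .
\]
Thus $\log N=\Theta(p)$.

\paragraph{The registers.}
Let $\iota:\F_p\to\Z_m$ be the embedding $\iota(v)=Mv$. Let $H$ be the set $\F_p\times\F_p\times\Z_m$ with the group law
\[
(a,b,z)(a',b',z')=\Big(a+a',\ b+b',\ z+z'+\iota\big(\tfrac{ab'-a'b}2\big)\Big).
\]
The element $w=(0,0,1)$ is central. The elements with $z\in\iota(\F_p)$ form the Heisenberg group $H_0$ of order $p^3$, whose center is $C=\langle w^M\rangle$. The elements
\[
h_0=(1,0,0),\qquad h_+=(1,-2,0),\qquad h_-=(1,-2q,0),\qquad h_2=(0,1,0)
\]
generate subgroups $L_0,L_+,L_-,L_2$ of order $p$. These are four distinct lines in the plane $z=0$.

\paragraph{The lamp.}
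Let $\Lambda=(H\times H)\rtimes\langle\sigma\rangle$, where the involution $\sigma$ exchanges the two factors, and let $\Lambda_0=(H_0\times H_0)\rtimes\langle\sigma\rangle$. We use four subgroups $A_i\le\Lambda_0$ with generating sets $S_i^0$:
\[
\begin{array}{ll}
A_0=(L_0\times L_0)\rtimes\langle\sigma\rangle,\qquad & S_0^0=\{\sigma,\ (h_0,1)^{\pm1}\},\\[2pt]
A_1=L_+\times L_-, & S_1^0=\{(h_+,1)^{\pm1},\ (1,h_-)^{\pm1}\},\\[2pt]
A_2=(L_2\times L_2)\rtimes\langle\sigma\rangle, & S_2^0=\{\sigma,\ (h_2,1)^{\pm1}\},\\[2pt]
A_3=C\times1, & S_3^0=\{(w^M,1)^{\pm1}\}.
\end{array}
\]
Write $u_i=u_{A_i}$ and $\Delta_i^0=\sum_{s\in S_i^0}(1-s)$. Each $\Cay(A_i,S_i^0)$ has diameter at most $2p$. By Fact~\ref{fact:gap}, every representation $\rho$ of $\Lambda_0$ satisfies
\begin{equation}\label{eq:fast}
\|\rho(e^{-\ell\Delta_i^0})-\rho(u_i)\|\le e^{-\ell/(4p^2)} .
\end{equation}

\paragraph{Representations.}
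Write $\mathbf e(v)=e^{2\pi\mathrm iv}$. For $1\le k<p$, the Schr\"odinger representation $\pi_k$ of $H$ acts on functions $f:\F_p\to\C$ by
\[
(\pi_k(a,b,z)f)(s)=\mathbf e\Big(\frac{kz}m\Big)\,\mathbf e\Big(\frac{k(bs+ab/2)}p\Big)\,f(s+a),
\]
where $bs+ab/2$ is computed in $\F_p$. Its character equals $p\,\mathbf e(kz/m)$ at $(0,0,z)$ and vanishes elsewhere. The restrictions of the $\pi_k$ to $H_0$ are therefore irreducible and distinct. Together with the $p^2$ characters of $H_0/C$ they are all the irreducible representations of $H_0$, since the squares of the dimensions add up to $p^3$.

Define a representation $\rho_k$ of $\Lambda$ on $\C^p\oplus\C^p$ by letting $\sigma$ exchange the summands and setting
\[
\rho_k(h,h')=\diag(\pi_k(h),\pi_k(h')).
\]
For fixed $k$ and $j\in\{0,+,-,2\}$, let $P_j=\pi_k(u_{L_j})$.

\begin{lemma}\label{lem:gauss}
Each $P_j$ has rank one, and $\Tr(P_jP_{j'})=1/p$ for $j\ne j'$. Moreover,
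\[
P_0(P_++P_-)P_2=0 .
\]
For $k=1$ we have $\Tr(P_0P_\pm P_2)=\pm p^{-3/2}$.
\end{lemma}
\begin{proof}
The first two claims follow from the character formula. A product of elements of $L_0,L_+,L_2$, in this order, has first two coordinates zero exactly when it has the form
\[
(-v,0,0)(v,-2v,0)(0,2v,0)=(0,0,\iota(v^2)),\qquad v\in\F_p .
\]
With $L_-$ in place of $L_+$ the result is $(0,0,\iota(qv^2))$. Therefore
\[
\Tr(P_0P_+P_2)=\frac1{p^2}\sum_{v\in\F_p}\mathbf e(kv^2/p),\qquad
\Tr(P_0P_-P_2)=\frac1{p^2}\sum_{v\in\F_p}\mathbf e(kqv^2/p).
\]
The values $v^2$ and $qv^2$ together cover each element of $\F_p$ exactly twice, so the two traces add up to zero. Since $P_0$ and $P_2$ have rank one and $\Tr(P_0P_2)\neq0$, the operator $P_0(P_++P_-)P_2$ is a multiple of $P_0P_2$. Its trace is zero, so it vanishes. The last claim is Gauss's evaluation $\sum_v\mathbf e(v^2/p)=\sqrt p$ for $p\equiv1\pmod4$.
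\end{proof}

The subgroup $A_3$ serves to remove representations that are not covered by this cancellation.

\begin{lemma}\label{lem:cancel}
Every nontrivial irreducible representation $\rho$ of $\Lambda_0$ satisfies $\rho(u_3)=0$ or $\rho(u_0u_1u_2)=0$.
\end{lemma}
\begin{proof}
Suppose that both operators are nonzero. By Clifford's theorem there are irreducible representations $\pi,\pi'$ of $H_0$ such that the restriction of $\rho$ to $H_0\times H_0$ is a sum of copies of $\pi\otimes\pi'$ and $\pi'\otimes\pi$.

Since $\rho(u_0)$ and $\rho(u_2)$ are nonzero, each of $\pi,\pi'$ has a nonzero $L_0$-invariant vector and a nonzero $L_2$-invariant vector. A character of $H_0/C$ with this property is trivial. So each of $\pi,\pi'$ is either trivial or one of the $\pi_k$. Since $\rho(u_3)\ne0$, one of them has a nonzero $C$-invariant vector and must be trivial. Say that $\pi'$ is trivial.

If $\pi$ is also trivial, then $\rho$ is the sign character of $\langle\sigma\rangle$ and $\rho(u_0)=0$, a contradiction. Otherwise $\pi=\pi_k$. By Frobenius reciprocity, $\rho$ is then contained in the representation induced from $\pi_k\otimes1$, which is the restriction of $\rho_k$ to $\Lambda_0$. In block form,
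\begin{equation}\label{eq:blocks}
\rho_k(u_i)=\frac12\begin{pmatrix}P_i&P_i\\P_i&P_i\end{pmatrix}\ \ (i=0,2),\qquad
\rho_k(u_1)=\begin{pmatrix}P_+&0\\0&P_-\end{pmatrix},\qquad
\rho_k(u_3)=\begin{pmatrix}0&0\\0&\mathrm{Id}\end{pmatrix}.
\end{equation}
Every block of $\rho_k(u_0u_1u_2)$ equals $\frac14P_0(P_++P_-)P_2$, which is zero by Lemma~\ref{lem:gauss}. This is again a contradiction.
\end{proof}

\section{Sensitivity of the mixing time}\label{sec:sensitive}

Here we prove Theorems~\ref{thm:sensitive} and~\ref{thm:weights}. Let $w_1=(w,1)$ and $w_2=(1,w)$. Let $G$ be the spaced lamplighter with lamp group $\Lambda$, with $r=4$ and $I=\Z_{4N}$, and with
\[
S_1=S_1^0\cup\{w_1^{\pm1},w_2^{\pm1}\},\qquad S_i=S_i^0\quad(i=0,2,3).
\]
This is a Cayley graph of $\Gamma=\Lambda\wr\Z_{4N}$ of degree $2+3+8+3+2=18$. We consider three modifications:
\begin{itemize}
\item $G'$ is obtained by adding $w_2^{\pm2}$ to $S_1$;
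\item $G''$ is obtained by adding both $w_1^{\pm2}$ and $w_2^{\pm2}$ to $S_1$;
\item $G_\delta$ is obtained by giving $w_2^{\pm1}\in S_1$ the rate $1+\delta$.
\end{itemize}
The order of $\Gamma$ is $n=4N(2p^4m^2)^{4N}$, so
\begin{equation}\label{eq:size}
\log N=\Theta(\log\log n),\qquad \log p=\Theta(\log\log\log n).
\end{equation}

\subsection{Equal rates mix quickly}

\begin{proposition}\label{prop:fast}
$\tau(G)=\Theta(N^2)$ and $\tau(G'')=\Theta(N^2)$.
\end{proposition}
\begin{proof}
The lower bounds come from the position. For the upper bounds, we show that the conditional collision probability of the lamps is $1+o(1)$ for most trajectories of duration $O(N^2)$. Limits are taken as $p\to\infty$.

\emph{A good set of trajectories.} Let $T^*$ be the hitting time of $16N$. Planar Brownian motion almost surely stays away from the origin during the time interval $[1,5]$. By scaling and Fact~\ref{fact:rk}, there is an absolute $\eta>0$ such that, with probability at least $0.95$, the walker spends time at least $\eta N$ at every integer in $(11N,15N]$ before $T^*$. These integers cover all residues modulo $4N$.

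Let $t=C_0N^2$, where the absolute constant $C_0$ is so large that $\Pr(T^*\le t)\ge0.95$ and that $W_t\bmod4N$ is within $0.1$ of uniform.

Call a sojourn \emph{short} if its full length is less than $\sqrt N$, and put $J=\lceil\log^2N\rceil$. At most $4C_0$ disjoint time intervals longer than $N^2/4$ fit in $[0,t]$. By Fact~\ref{fact:exit}, a given lamp therefore begins more than $J$ sojourns by time $t$ with probability at most
\[
\Pr(\mathrm{Bin}(J,1/2)\le4C_0)=o(1/N).
\]
The full lengths of its sojourns are independent exponentials of mean $N/2$. So at least three of the first $J$ are short with probability at most $(2J/\sqrt N)^3=o(1/N)$.

Take a union bound over the $4N$ lamps. With probability at least $0.9-o(1)$, we have $T^*\le t$ and every lamp satisfies the following up to time $t$:
\begin{enumerate}
\item[(a)] its sojourns of type $1$ have total length at least $\eta N$;
\item[(b)] at most two of its sojourns are short.
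\end{enumerate}
Fix such a trajectory and a lamp $x\in[0,4N)$.

\emph{Separating the Abelian walk.} In both $G$ and $G''$, the element $\Delta_1-\Delta_1^0$ is supported on the center $Z=\langle w_1,w_2\rangle$ of $H\times H$ and commutes with $\sigma$. Hence it is central in the group algebra of $\Lambda$, and \eqref{eq:product} becomes
\[
\nu_x=\kappa\,\nu^0,\qquad \kappa=e^{-\ell(\Delta_1-\Delta_1^0)},\qquad
\nu^0=e^{-\ell_1\Delta^0_{i_1}}\cdots e^{-\ell_K\Delta^0_{i_K}} .
\]
Here $\ell\ge\eta N$ is the total length in (a), and $\nu^0$ is a distribution on $\Lambda_0$.

\emph{The factor $\nu^0$.} For $j\in\{0,1,2\}$, consider the first sojourn at the point $x+(4j+2)N$. The two sojourns just before it must be at $x+4jN$ and $x+(4j+1)N$. This gives three disjoint runs of consecutive types $0,1,2$. There are also three sojourns of type $3$, at the points $x+(4j+3)N$. All of these sojourns end before $T^*$.

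By (b), one of the three runs contains no short sojourn, and one of the three sojourns of type $3$ is not short. Every factor of $\rho(\nu^0)$ is a contraction. So Lemma~\ref{lem:cancel}, \eqref{eq:fast} and Fact~\ref{fact:cp} give
\[
\|\nu^0-u_{\Lambda_0}\|_2\le3\exp\big(-\sqrt N/(4p^2)\big).
\]

\emph{The factor $\kappa$.} We have $\Lambda=Z\Lambda_0$ and $Z\cap\Lambda_0=C\times C$. So $\kappa u_{\Lambda_0}$ has the same normalized collision probability as the projection of $\kappa$ to $Z/(C\times C)\cong\Z_M^2$. For $|k|\le M/2$ we have $2-2\cos(2\pi k/M)\ge16k^2/M^2$, and the extra generators of $G''$ only increase the eigenvalues. Since $\ell\ge\eta p^2M^2$,
\[
\cp(\kappa u_{\Lambda_0})\le\Big(\sum_{k\in\Z}e^{-32\eta p^2k^2}\Big)^2=1+O\big(e^{-32\eta p^2}\big).
\]

\emph{Conclusion.} Convolution with $\kappa$ does not increase the $\ell_2$ norm. Using $|\Lambda|=2p^4N$ and $\log N=\Theta(p)$, we get for large $p$
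\[
\chi(\nu_x)\le\chi(\kappa u_{\Lambda_0})+|\Lambda|^{1/2}\|\nu^0-u_{\Lambda_0}\|_2\le1/N .
\]
By Lemma~\ref{lem:product}, the conditional collision probability of all the lamps is at most $(1+N^{-2})^{4N}=1+o(1)$. So on good trajectories the conditional law of the lamps is $o(1)$-close to uniform. Averaging over trajectories, the walk at time $t$ is within $0.1+o(1)$ of the product of the uniform lamp distribution with the law of $W_t\bmod4N$. It is therefore within $0.2+o(1)<1/4$ of uniform.
\end{proof}

\subsection{Unequal rates mix slowly}

\begin{proposition}\label{prop:slow}
For $0<\delta\le1$,
\[
\tau(G_\delta)\ge\Omega\Big(\frac{N^2\log N}{\log(p/\delta)}\Big),\qquad\text{and}\qquad
\tau(G')\ge\Omega\Big(\frac{N^2\log N}{\log p}\Big).
\]
\end{proposition}
\begin{proof}
We apply Lemma~\ref{lem:lower} with $\rho=\rho_1$. It has no nonzero invariant vector, because $w_1w_2$ acts as the scalar $\mathbf e(1/m)$.

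Let $\theta=2-2\cos(2\pi/m)$, so that $16\le\theta N\le4\pi^2$. For $G_\delta$, the element $\Delta_1-\Delta_1^0$ acts on the two summands by the scalars $\theta$ and $(1+\delta)\theta$. The same is true for $G'$ with $\delta=4\cos^2(\pi/m)\in[1,4]$, so we treat the two cases together. This element still commutes with $\Delta_1^0$. Define
\[
\alpha_\ell=e^{-\theta\ell},\qquad\beta_\ell=e^{-(1+\delta)\theta\ell},\qquad b(\ell)=\frac{\alpha_\ell-\beta_\ell}{2p},
\]
\[
R_1(\ell)=\diag(\alpha_\ell P_+,\ \beta_\ell P_-),\qquad R_i(\ell)=\rho(u_i)\quad(i=0,2,3).
\]

\emph{Condition (i).} This follows from \eqref{eq:fast} and \eqref{eq:blocks}, since $4p^2\le N^{1/4}$ for large $p$.

\emph{Condition (ii).} By Lemma~\ref{lem:gauss}, we can choose unit vectors $\varphi_0,\varphi_2$ in the ranges of $P_0,P_2$ with $\ip{\varphi_0,\varphi_2}=p^{-1/2}$. The same lemma then gives
\[
\ip{\varphi_0,P_\pm\varphi_0}=\ip{\varphi_2,P_\pm\varphi_2}=1/p,\qquad
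\ip{\varphi_0,P_\pm\varphi_2}=\pm1/p .
\]
For $i\in\{0,2\}$, the operator $R_i(\ell)$ is the rank one projection onto $\xi_i=(\varphi_i,\varphi_i)/\sqrt2$. Write $[X]$ for the matrix $(\ip{\xi_i,X\xi_j})_{i,j\in\{0,2\}}$. Then
\[
[\mathrm{Id}]=\begin{pmatrix}1&p^{-1/2}\\p^{-1/2}&1\end{pmatrix},\qquad
[R_3(\ell)]=\frac12[\mathrm{Id}],\qquad
[R_1(\ell)]=\frac1{2p}\begin{pmatrix}\alpha_\ell+\beta_\ell&\alpha_\ell-\beta_\ell\\ \alpha_\ell-\beta_\ell&\alpha_\ell+\beta_\ell\end{pmatrix}.
\]
Take $\xi=\xi_0$. The types $i_1,\dots,i_K$ alternate in parity, and the operators of even type have rank one. So $\ip{\xi,R_{i_1}(\ell_1)\cdots R_{i_K}(\ell_K)\xi}$ is a product of entries of these three matrices.

Each index $j$ of odd type contributes one entry of $[R_{i_j}(\ell_j)]$, which is at least $b(\ell_j)$. There are at most two further factors, which are entries of $[\mathrm{Id}]$ and have product at least $1/p$. They occur only when the first or last type is even, and they are then covered by the factor $b\le1/(2p)$ of that index. This proves (ii).

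\emph{Condition (iii).} The variable $v=\theta\ell$ is exponential with mean in $[4,20]$. Using $1-e^{-s}\ge s/(1+s)$ and $\log(1+s)\le\sqrt s$,
\[
-\log b(\ell)=\log(2p)+v-\log(1-e^{-\delta v})\le\log(2p)+v+\log(1+1/\delta)+v^{-1/2}.
\]
Since $\E v\le20$ and $\E v^{-1/2}\le1$, condition (iii) holds with $B=\log(2p)+\log(1+1/\delta)+21$. Lemma~\ref{lem:lower} now gives both bounds.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sensitive} and~\ref{thm:weights}]
Every generator added in $G'$ or $G''$ is the square of a generator of $G$. All four walks have total jump rate between $18$ and $22$, so $\tmix=\Theta(\tau)$ for each of them. The theorems follow from Propositions~\ref{prop:fast} and~\ref{prop:slow} together with \eqref{eq:size}.
\end{proof}

{\small
\begin{thebibliography}{DJRVZ24}

\bibitem[BT16]{BT16}
E.~Breuillard and M.~Tointon, \emph{Nilprogressions and groups with moderate growth}, Adv. Math. 289 (2016).

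\bibitem[BZ21]{BZ21}
J.~Brieussel and T.~Zheng, \emph{Speed of random walks, isoperimetry and compression of finitely generated groups}, Ann. of Math. 193 (2021).

\bibitem[DJRVZ24]{DJRVZ24}
T.~d'Orsi, C.~Jones, J.~Ruotolo, S.~Vadhan and J.~Zhang, \emph{Sparsest cut and eigenvalue multiplicities on low degree Abelian Cayley graphs}, arXiv:2412.17115 (2024).

\bibitem[DP13]{DP13}
J.~Ding and Y.~Peres, \emph{Sensitivity of mixing times}, Electron. Commun. Probab. 18 (2013).

\bibitem[DSC93]{DSC93}
P.~Diaconis and L.~Saloff-Coste, \emph{Comparison techniques for random walk on finite groups}, Ann. Probab. 21 (1993).

\bibitem[DSC94]{DSC94}
P.~Diaconis and L.~Saloff-Coste, \emph{Moderate growth and random walk on finite groups}, Geom. Funct. Anal. 4 (1994).

\bibitem[Guo26]{Guo26}
D.~Guo, \emph{Random walks on vertex-transitive graphs with moderate growth}, arXiv:2611.41534 (2026).

\bibitem[Her18]{Her18}
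J.~Hermon, \emph{On sensitivity of uniform mixing times}, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).

\bibitem[HJ97]{HJ97}
O.~H\"aggstr\"om and J.~Jonasson, \emph{Rates of convergence for lamplighter processes}, Stochastic Process. Appl. 67 (1997).

\bibitem[HK24]{HK24}
J.~Hermon and G.~Kozma, \emph{Sensitivity of mixing times of Cayley graphs}, Canad. J. Math. 76 (2024).

\bibitem[KP13]{KP13}
M.~Kassabov and I.~Pak, \emph{Groups of oscillating intermediate growth}, Ann. of Math. 177 (2013).

\bibitem[LP17]{LP17}
D.~A.~Levin and Y.~Peres, with contributions by E.~L.~Wilmer, \emph{Markov chains and mixing times}, 2nd ed., American Mathematical Society, 2017.

\bibitem[PR04]{PR04}
Y.~Peres and D.~Revelle, \emph{Mixing times for random walks on finite lamplighter groups}, Electron. J. Probab. 9 (2004).

\bibitem[RY99]{RY99}
D.~Revuz and M.~Yor, \emph{Continuous martingales and Brownian motion}, 3rd ed., Springer, 1999.

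\end{thebibliography}
}
\end{document}
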